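\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,dsfont}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conditionA}{Condition}
\renewcommand{\theconditionA}{A\arabic{conditionA}}
\numberwithin{equation}{section}

\newcommand{\bb}{\mathbb}
\newcommand{\bG}{\mathbf G}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ee}{\varepsilon}
\newcommand{\one}{\mathds 1}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\DeclareMathOperator{\rad}{rad}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Common divisors and limit theorems for the coefficients]
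{Common divisors, moderate deviations and local limit theorems for the
coefficients of random walks on the general linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_n=g_n\cdots g_1$ be a product of independent and identically distributed
integer matrices with an exponential moment. We assume that the Zariski closure
of the walk is connected and semisimple; the group it generates may be thin.
Given polynomials in the coefficients whose common zeros have codimension at
least two, we prove that the greatest common divisor of their values at $G_n$
has a polynomial tail, and we find its limit law. In other words, Ekedahl's
geometric sieve holds for every such walk. For instance, the probability that
two coefficients of a lazy walk generating $\SL_d(\bb Z)$ are coprime converges
exponentially fast to an Euler product. We then obtain Cram\'er type moderate
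deviation expansions and local limit theorems for the coefficients jointly with
their common divisor, and for ratios of coefficients reduced to lowest terms.
The main tool is an auxiliary polynomial which vanishes on many independent
random translates of a subvariety.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and objectives}
Let $(g_n)_{n\geq1}$ be independent random matrices with a common law $\mu$ on
$\GL(V)$, where $V=\bb R^d$, and let
\[
G_n=g_n\cdots g_1,\qquad n\geq1 .
\]
The study of the coefficients $\langle f,G_nv\rangle$, for $v\in V$ and
$f\in V^*$, goes back to Furstenberg and Kesten \cite{FK60}. For invertible
matrices, the basic limit theorems come from the work of Le Page \cite{LeP82}
and Guivarc'h and Raugi \cite{GR85}; see the books \cite{BL85,BQ16}. Xiao, Grama
and Liu \cite{XGL23} refined the central limit theorem for
$\log|\langle f,G_nv\rangle|$ to a Cram\'er type expansion and a local limit
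theorem with moderate deviations. The hypotheses of several limit theorems for
$G_n$ have since been weakened, see \cite{Pen24,GQX26,CSXZ26,BM26,Jir26}.

In \cite{XGL23}, the passage from norms to coefficients rests on a regularity
estimate. If $\mu$ has an exponential moment and is strongly irreducible and
proximal, then for unit vectors $v$ and $f$,
\begin{equation}\label{intro-local}
\bb P\Big(\log\frac{\|G_nv\|}{|\langle f,G_nv\rangle|}\geq k\Big)\leq Ce^{-ck},
\qquad n\geq k\geq1 .
\end{equation}
Estimates of this type also hold over other local fields, but they concern one
absolute value at a time. When the matrices have integer entries, a coefficient
has a size at every prime, and its arithmetic depends on all of these sizes
together. The first example is
\[
\log\gcd(a,b)=\sum_p-\log\max\{|a|_p,|b|_p\} .
\]
Results at single places do not control this sum. In particular, they do not say
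whether two coefficients of $G_n$ are coprime with a probability bounded away
from zero.

The first objective of this paper is to prove the global counterpart of
\eqref{intro-local}. Suppose that $\mu$ is carried by $\GL_d(\bb Z)$ and that
the Zariski closure $\bG$ of the walk is connected and semisimple. Let
$P_1,\ldots,P_r$ be integer polynomials in the coefficients whose common zero
set $Z\subset\bG$ has codimension at least two, and let
$D(g)=\gcd(P_1(g),\ldots,P_r(g))$. We show that
\begin{equation}\label{intro-global}
\bb P\big(\log D(G_n)>k\big)\leq Ce^{-ck},\qquad n\geq k\geq1 .
\end{equation}
Thus the numbers $P_j(G_n)$, which are typically exponentially large, have a
common divisor of order one. Its limit law is the one predicted by congruences.
For example, if $\mu$ charges the identity and generates $\SL_2(\bb Z)$, then
\begin{equation}\label{intro-example}
\bb P\big(\text{the two diagonal entries of $G_n$ are coprime}\big)
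=\prod_p\Big(1-\frac1{p(p+1)}\Big)+O(e^{-cn}).
\end{equation}

The difficulty lies in the large primes. Expansion in finite quotients
\cite{BGS10,SGV12} shows that $G_n$ is equidistributed modulo primes
$p\leq e^{cn}$, for a small $c$. This is the basis of the affine sieve and of
the large sieve for random walks \cite{BGS10,SGS13,Kow08}. The values $P_j(G_n)$
are in general much larger than $e^{cn}$, and the walk may visit only a small
power of the number of integer matrices of its size. When all integer points of
a box are counted, the large primes are removed by the geometric sieve of
Ekedahl \cite{Eke91}, developed by Poonen \cite{Poo03} and Bhargava
\cite{Bha14}. Browning and Heath-Brown \cite{BHB21} extended it to quadrics, and
Cao and Huang \cite{CH20} studied the related existence problem for arithmetic
groups. These arguments use the abundance of integer points, which a thin group
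does not have. For commutative groups, bounds of the form $\log D\leq\ee n$ were
obtained from the subspace theorem by Bugeaud, Corvaja and Zannier \cite{BCZ03}
and by Levin \cite{Lev19}. We know of no earlier bound of this form for general
walks on semisimple groups.

The second objective is to extend the two theorems of \cite{XGL23} to this global
setting. Let $\lambda_1$, $\sigma^2$ and $\zeta$ be the Lyapunov exponent, the
asymptotic variance and the Cram\'er series of the walk. Under strong
irreducibility and proximality we prove that, for each integer $k\geq1$ and
uniformly in $|t|=o(\sqrt n)$,
\begin{multline}\label{intro-llt}
\bb P\big(\log|\langle f,G_nv\rangle|-n\lambda_1-\sigma t\sqrt n\in[a_1,a_2],\
D(G_n)=k\big)\\
=\frac{(a_2-a_1)\,\hh_n(D=k)+o(1)}{\sigma\sqrt{2\pi n}}\,
e^{-\frac{t^2}2+\frac{t^3}{\sqrt n}\zeta(\frac t{\sqrt n})},
\end{multline}
where $\hh_n$ is a Haar measure on a coset in $\GL_d(\Zh)$. We also prove the
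corresponding Cram\'er type expansions, and the same statements for the
coefficient divided by $D(G_n)$.

The condition on the codimension cannot be dropped, as one sees by taking a
single coefficient. Our method gives no information on problems of codimension
one, such as square-free values.

\subsection{Proof strategy}
To bound the large divisors, write $G_n=HW$, where $H$ is the product of the last
$\delta n$ steps, and replace $H$ by $M$ independent copies $H_1,\ldots,H_M$. By
Jensen's inequality, it suffices to show that the numbers $D(H_iW)$ are very
unlikely to be large simultaneously. Since $Z$ has codimension two, a count of
dimensions gives a polynomial $F$ of degree $O(\sqrt M)$ which vanishes on all
the translates $H_i^{-1}Z$. Each $D(H_iW)$ divides the integer $F(W)$. The
translates are in general position, so a large prime power divides only a bounded
number of the $D(H_iW)$. Hence $M$ nearly coprime integers divide one integer of
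size about $\|W\|^{C\sqrt M}$, and one of them is at most about
$\|W\|^{C/\sqrt M}$. For large $M$, this falls in the range where the walk is
equidistributed.

The ingredients of this argument are classical. Auxiliary polynomials are a
standard tool of Diophantine approximation, and were used to bound common
divisors in \cite{GFP24}. Translates in general position are used to escape from
subvarieties in \cite{EMO05}. The new step is to apply them to independent
copies of a part of the walk.

For \eqref{intro-llt} we use the change of measure of \cite{XGL23} and, as in
that paper, we slice according to the distance from $G_nv$ to $\ker f$. The
estimates behind \eqref{intro-global} reduce the problem to one fixed modulus.
That case is treated with a transfer operator twisted by a finite group, as in
\cite{BQ16,BGS11}.

\section{Main results}

\subsection{Notation and conditions}
Let $d\geq2$ and equip $V=\bb R^d$ with the Euclidean norm. Let $\mu$ be a
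probability measure on $\GL_d(\bb Z)$, with support $S$. We write $\Gamma_\mu$
for the semigroup generated by $S$, and $\bG$ for its Zariski closure, which is
an algebraic group defined over $\bb Q$. Put $m=\dim\bG$,
$\Gamma=\bG\cap\GL_d(\bb Z)$ and $N(g)=\max\{\|g\|,\|g^{-1}\|\}$.

\begin{conditionA}\label{A1}
For some $\eta>0$, we have $\int N(g)^\eta\mu(dg)<\infty$.
\end{conditionA}

\begin{conditionA}\label{A2}
The group $\bG$ is non-trivial, connected and semisimple.
\end{conditionA}

Fix polynomials $P_1,\ldots,P_r$ in the entries of a matrix, with integer
coefficients, and let $Z$ be the set of their common zeros in $\bG(\bb C)$.

\begin{conditionA}\label{A3}
There is an integer $\varrho\geq2$ such that $\dim Z\leq m-\varrho$.
\end{conditionA}

If $\bG=\SL_d$, any two distinct entries satisfy \ref{A3}. Let
$\Zh=\prod_p\bb Z_p$. For $g\in\GL_d(\Zh)$ and an integer $q\geq1$, we write
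$q\mid D(g)$ if $P_j(g)\equiv0\bmod q$ for all $j$, and we let
$D(g)\in\{1,2,\ldots,\infty\}$ be the supremum of these $q$. For an integer
matrix, $D(g)$ is the greatest common divisor of the $P_j(g)$, and $D(g)=\infty$
means that they all vanish.

Let $\Delta$ be the closed subgroup of $\GL_d(\Zh)$ generated by the elements
$ab^{-1}$, where $a,b\in S^k$ and $k\geq1$. It is normalized by $S$, and $S^n$
is contained in a single coset of $\Delta$. We denote by $\hh_n$ the translate to
this coset of the Haar probability measure of $\Delta$. The sequence $(\hh_n)$ is
periodic, see Lemma \ref{lem-equi}. If $S$ contains the identity, then $\hh_n$ is
the Haar measure of the closure of $\Gamma_\mu$, for all $n$.

The last condition is needed only in Theorems \ref{thm-cramer} and
\ref{thm-llt}.

\begin{conditionA}\label{A4}
The semigroup $\Gamma_\mu$ preserves no finite union of proper non-zero subspaces
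of $V$, and one of its elements has a unique eigenvalue of maximal modulus, which
is simple.
\end{conditionA}

For $x=\bb Rv\in\bb P(V)$ and $y=\bb Rf\in\bb P(V^*)$, set
\[
g\cdot x=\bb Rgv,\qquad \sigma(g,x)=\log\frac{\|gv\|}{\|v\|},\qquad
\delta(y,x)=\frac{|\langle f,v\rangle|}{\|f\|\|v\|}.
\]
Let $d(\cdot,\cdot)$ be the angular distance on $\bb P(V)$ and $\mathscr B_\gamma$
the space of $\gamma$-H\"older functions. Under \ref{A1} and \ref{A4}, the chain
$(G_n\cdot x)$ has a unique invariant probability measure $\nu$, and the operator
\[
\mathscr P_z\varphi(x)=\int e^{z\sigma(g,x)}\varphi(g\cdot x)\,\mu(dg)
\]
has a dominant eigenvalue $\kappa(z)$, analytic near $0$. With
$\Lambda=\log\kappa$, we have $\lambda_1=\Lambda'(0)$ and
$\sigma^2=\Lambda''(0)>0$. The Cram\'er series $\zeta$ is defined near $0$ by
\begin{equation}\label{def-zeta}
s\Lambda'(s)-\Lambda(s)=\frac{w^2}2-w^3\zeta(w)
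\qquad\text{whenever}\quad\Lambda'(s)=\lambda_1+\sigma w .
\end{equation}
The letters $c,C$ stand for positive constants, not necessarily the same at each
occurrence, which may depend on $\mu$ and on the $P_j$.

\subsection{Common divisors}
Our main result is the following tail estimate.

\begin{theorem}\label{thm-tail}
Assume \ref{A1}, \ref{A2} and \ref{A3}. There exist $c,C>0$ such that for all
$n\geq k\geq1$,
\begin{equation}\label{eq-tail}
\bb P\big(D(G_n)>e^k\big)\leq Ce^{-ck},
\end{equation}
and for all $n\geq1$ and $T\geq1$,
\begin{equation}\label{eq-sieve}
\bb P\big(p\mid D(G_n)\text{ for some prime }p>T\big)\leq C\big(T^{1-\varrho}+e^{-cn}\big).
\end{equation}
\end{theorem}

Inequality \eqref{eq-sieve} is the geometric sieve for the walk. The next theorem
identifies the limit law. Put $\Xi(g)=(D(g),\,g\bmod D(g))$ if $D(g)$ is finite,
and $\Xi(g)=\infty$ otherwise.

\begin{theorem}\label{thm-law}
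Assume \ref{A1}, \ref{A2} and \ref{A3}. Then $D$ is finite $\hh_n$-almost surely,
and the total variation distance between the law of $\Xi(G_n)$ and the law of
$\Xi$ under $\hh_n$ tends to $0$. Moreover, there is $c>0$ such that
\begin{equation}\label{eq-coprime}
\bb P\big(D(G_n)=1\big)=\hh_n(D=1)+O(e^{-cn}).
\end{equation}
\end{theorem}

Suppose that $S$ contains the identity and generates $\SL_d(\bb Z)$ as a group.
Then $\hh_n$ is the product of the Haar measures of the groups $\SL_d(\bb Z_p)$.
Two entries in the same row of $G_n$ are therefore coprime with probability
\[
\prod_p\Big(1-\frac{p^{d-2}-1}{p^d-1}\Big)+O(e^{-cn}).
\]
Among the $p(p^2-1)$ elements of $\SL_2(\bb F_p)$, exactly $p-1$ have zero
diagonal, which gives \eqref{intro-example}.

Another example is provided by the random Heegaard splittings of Dunfield and
Thurston \cite{DT06}, of genus $\ell\geq2$. Here $S$ generates
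$\mathrm{Sp}_{2\ell}(\b Z)$ and, let us say, contains the identity. The first
homology group of the $3$-manifold is the cokernel of an $\ell\times\ell$ block
of $G_n$. It is cyclic exactly when the minors of order $\ell-1$ of this block
are coprime, and these minors vanish in codimension three. Counting the
Lagrangian subspaces of $\bb F_p^{2\ell}$ which meet a given one in dimension at
most one, we find that the homology is cyclic with probability
\[
\prod_p\Big[\Big(1+\frac{1-p^{-\ell}}{p-1}\Big)\prod_{i=1}^\ell\frac1{1+p^{-i}}\Big]
+O(e^{-cn}).
\]

Since $\Gamma_\mu$ can be any Zariski dense subsemigroup of $\Gamma$, we also
obtain a local-global principle for thin semigroups.

\begin{corollary}\label{cor-lg}
Assume \ref{A1}, \ref{A2} and \ref{A3}, with $\bG$ simply connected. Suppose that
for every $q\geq1$ there is $g\in\Gamma_\mu$ such that no prime factor of $q$
divides $D(g)$. Then $\limsup_n\bb P(D(G_n)=1)>0$, and the set
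$\{g\in\Gamma_\mu:D(g)=1\}$ is Zariski dense in $\bG$.
\end{corollary}

\subsection{Moderate deviation expansions}
For unit vectors $v\in V$, $f\in V^*$ and for $\theta\in\{0,1\}$, put
$x=\bb Rv$, $y=\bb Rf$ and
\[
X_n=\log|\langle f,G_nv\rangle|-n\lambda_1,\qquad
X_n^\theta=X_n-\theta\log D(G_n),
\]
with the convention $X_n^\theta=X_n$ when $D(G_n)=\infty$. For example, let
$P_1=g_{11}$ and $P_2=g_{12}$, and let $v,f$ be the first basis vectors. Then
$X_n^1+n\lambda_1$ is the logarithmic size of the numerator of
$(G_n)_{11}/(G_n)_{12}$ in lowest terms.

In the next two theorems, $\varphi$ is a real continuous function on $\bb P(V)$,
$\chi$ is a real bounded function on $\{1,2,\ldots,\infty\}$, and $(a_n)$ is a
sequence of positive numbers with $a_n=o(\sqrt n)$. We abbreviate
\[
U_n=\varphi(G_n\cdot x)\,\chi(D(G_n)),\qquad
\overline U_n=\nu(\varphi)\int\chi(D(g))\,\hh_n(dg),
\]
and write $\Phi$ for the standard normal distribution function.

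\begin{theorem}\label{thm-cramer}
Assume \ref{A1}--\ref{A4}. As $n\to\infty$, uniformly in $t\in[0,a_n]$ and in the
unit vectors $v$ and $f$,
\begin{align*}
\frac{\bb E\big[U_n\one_{\{X_n^\theta\geq\sigma t\sqrt n\}}\big]}{1-\Phi(t)}
&=e^{\frac{t^3}{\sqrt n}\zeta(\frac t{\sqrt n})}\big[\overline U_n+o(1)\big],\\
\frac{\bb E\big[U_n\one_{\{X_n^\theta\leq-\sigma t\sqrt n\}}\big]}{\Phi(-t)}
&=e^{-\frac{t^3}{\sqrt n}\zeta(-\frac t{\sqrt n})}\big[\overline U_n+o(1)\big].
\end{align*}
\end{theorem}

\subsection{Local limit theorem with moderate deviations}
Set
\[
p_n(t)=\frac1{\sigma\sqrt{2\pi n}}\,
e^{-\frac{t^2}2+\frac{t^3}{\sqrt n}\zeta(\frac t{\sqrt n})} .
\]

\begin{theorem}\label{thm-llt}
Assume \ref{A1}--\ref{A4}. Let $\psi$ be a continuous function with compact
support on $\bb R$, or the indicator of a bounded interval. As $n\to\infty$,
uniformly in $|t|\leq a_n$ and in the unit vectors $v$ and $f$,
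\[
\bb E\big[U_n\,\psi(X_n^\theta-\sigma t\sqrt n)\big]
=p_n(t)\Big[\overline U_n\int_{\bb R}\psi(u)\,du+o(1)\Big].
\]
\end{theorem}

Taking $\theta=0$, $\varphi=1$ and $\chi=\one_{\{k\}}$ gives \eqref{intro-llt}.
The case $\theta=0$, $\chi=1$ of Theorems \ref{thm-cramer} and \ref{thm-llt} is
\cite[Theorems 2.1 and 2.2]{XGL23}, and is used in our proofs. It is stated there
for H\"older functions $\varphi$, and extends to continuous ones by uniform
approximation.

\section{Proof of the results on common divisors}

Conditions \ref{A1}, \ref{A2} and \ref{A3} are in force throughout this section.

\subsection{Spectral gap properties in finite quotients}
We write $E_q$ for the reduction modulo $q$ of a set $E$ of matrices, $\omega(q)$
for the number of distinct prime factors of $q$, and $\rad(q)$ for their product.

\begin{lemma}[\cite{Wei84,Nor87,SGV12}]\label{lem-sa}
Let $\Gamma'$ be a subgroup of $\Gamma$ which is Zariski dense in $\bG$.
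\begin{enumerate}
\item[(a)] The group $\Gamma'$ has a finitely generated Zariski dense subgroup.
Its closure in $\GL_d(\Zh)$ has finite index in the closure of $\Gamma$, and is
open in $\bG(\Zh)$ if $\bG$ is simply connected. There is $C$ such that
$|\Gamma'_q|\geq C^{-1-\omega(q)}q^m$ for all square-free $q$.
\item[(b)] If $\Sigma$ is a finite symmetric generating set of $\Gamma'$, there is
$c>0$ such that, for all square-free $q$ and all $\xi\in\ell^2(\Gamma'_q)$ with
zero sum,
\[
\sum_{a\in\Sigma}\|\xi(a\,\cdot)-\xi\|_2^2\geq c\|\xi\|_2^2 .
\]
\end{enumerate}
\end{lemma}

Part (b) is \cite[Theorem 1]{SGV12}. Part (a) is the strong approximation theorem
of Weisfeiler and Nori. That theorem is usually stated for finitely generated
subgroups of simply connected groups, so we recall the reduction. Choose a
finitely generated subgroup of $\Gamma'$ whose Zariski closure has maximal
dimension. The identity component $\mathbf H$ of this closure is normal in $\bG$.
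The image of $\Gamma'$ in $(\bG/\mathbf H)(\bb Q)$ is locally finite, hence finite
by Minkowski's bound, and so $\mathbf H=\bG$. Next, give the simply connected
cover $\widetilde\bG$ an integral structure for which $\widetilde\bG(\bb Z)$ maps
into $\Gamma$. Its image has finite index \cite[Theorem 4.1]{PR94}. The preimage
of $\Gamma'$ is thus Zariski dense, and its closure is open in
$\widetilde\bG(\Zh)$. The bound on $|\Gamma'_q|$ follows because, for large $p$,
the group $\widetilde\bG(\bb F_p)$ has at least $cp^m$ elements and the kernel of
the covering map has bounded order.

Let $\Theta_q$ be the subgroup of $\GL_d(\bb Z/q\bb Z)$ generated by $S$. Let
$\mathscr H_q$ be the space of functions on $\Theta_q$ whose sum over each coset
of the normal subgroup $\Delta_q$ is zero. This space is invariant under left and
right translations.

\begin{lemma}\label{lem-equi}
The sequence $(\hh_n)$ is periodic. For every $q\geq1$ there are $c,C>0$ such
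that, for all $n\geq1$ and $a\in\Theta_q$,
\begin{equation}\label{eq-equi}
\big|\bb P(G_n\equiv a\bmod q)-\hh_n(g\equiv a\bmod q)\big|\leq Ce^{-cn}.
\end{equation}
The constants can be chosen the same for all square-free $q$.
\end{lemma}

\begin{proof}
Let $\Delta_0$ be the abstract group generated by the elements $ab^{-1}$, with
$a,b\in S^k$ and $k\geq1$. For $g\in S$ we have $g\Delta_0g^{-1}\subset\Delta_0$.
Hence the Zariski closure of $\Delta_0$ is normal in $\bG$. All elements of $S$
have the same image in the quotient, which is therefore commutative, and trivial
by \ref{A2}. So $\Delta_0$ is Zariski dense. By Lemma \ref{lem-sa}(a), the group
$\Delta$ has finite index in the closure of $\Gamma$, which gives the periodicity.

By the same lemma, finitely many of the elements $ab^{-1}$ generate a Zariski
dense group whose closure is $\Delta$. Since $ab^{-1}=(ag)(bg)^{-1}$, we may take
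all these $a,b$ in a finite subset of $S^k$, for one value of $k$. Let $\mu_k$ be
the law of $G_k$, and put $\mathcal T\xi(h)=\bb E\,\xi(G_kh)$ for
$\xi\in\mathscr H_q$. Then
\[
\|\xi\|_2^2-\|\mathcal T\xi\|_2^2
=\frac12\sum_{a,b}\mu_k(a)\mu_k(b)\,\|\xi(ab^{-1}\cdot)-\xi\|_2^2\geq c\|\xi\|_2^2 .
\]
For square-free $q$, the inequality is Lemma \ref{lem-sa}(b), applied on each
coset of $\Delta_q$. For any fixed $q$, it holds with some $c>0$ because the
Cayley graph of $\Delta_q$ is connected. It follows that
$|\bb E\,\xi(G_n)|\leq Ce^{-cn}\|\xi\|_2$. Now take
$\xi=\one_{\{a\}}-|\Delta_q|^{-1}\one_{a\Delta_q}$.
\end{proof}

By Lemmas \ref{lem-sa}(a) and \ref{lem-equi}, there is a constant $A\geq1$, fixed
from now on, such that
\begin{equation}\label{eq-atom}
\max_a\bb P(G_n\equiv a\bmod q)\leq C^{1+\omega(q)}q^{-m}
\qquad\text{for square-free $q$ and $n\geq A\log q$.}
\end{equation}
We recall the Lang--Weil upper bound \cite{LW54}: a fixed system of integer
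polynomial equations, whose complex solution set has dimension at most $j$, has
$O(p^j)$ solutions modulo $p$. We apply it to the equations of $\bG$ together with
the $P_j$, and use the Chinese remainder theorem. By \eqref{eq-atom}, for all
$w\in\Gamma$,
\begin{equation}\label{eq-sqfree}
\bb P\big(q\mid D(G_nw)\big)\leq C^{1+\omega(q)}q^{-\varrho}
\qquad\text{for square-free $q$ and $n\geq A\log q$.}
\end{equation}

\begin{lemma}\label{lem-nonvan}
Let $Q$ be an integer polynomial in the entries of $j$ matrices which does not
vanish identically on $\bG^j$. There are $c,C>0$ such that, if $H_1,\ldots,H_j$
are independent and each $H_i$ has the law of $G_{k_i}$ with $k_i\geq k$, then
\[
\bb P\big(Q(H_1,\ldots,H_j)=0\big)\leq Ce^{-ck}.
\]
\end{lemma}

\begin{proof}
For large $k$, choose a prime $p\in[\frac12e^{k/A},e^{k/A}]$. Since $\bG^j$ is
irreducible, $Q$ has $O(p^{jm-1})$ zeros on $\bG^j$ modulo $p$. By
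\eqref{eq-atom}, each of them has probability $O(p^{-jm})$.
\end{proof}

Finally, by \ref{A1} and submultiplicativity, $\bb E\,N(G_k)^\eta\leq e^{Ck}$. So
there is a constant $L$ with
\begin{equation}\label{eq-norm}
\bb P\big(N(G_j)>e^{Lk}\big)\leq e^{-k},\qquad k\geq j\geq1 .
\end{equation}

\subsection{Auxiliary polynomials}
The results of this subsection are deterministic. We treat the translating
elements as variables, so that each polynomial is constructed once and for all.
The first lemma expresses that generic translates of $Z$ are in general position.

\begin{lemma}\label{lem-R}
There is an integer polynomial $R$ in the entries of $m$ matrices, not
identically zero on $\bG^m$, with the following property. For all
$h_1,\ldots,h_m,w\in\Gamma$, every integer which divides each of
$D(h_1w),\ldots,D(h_mw)$ also divides $R(h_1,\ldots,h_m)$.
\end{lemma}

\begin{proof}
The variety
\[
Y=\{(h_1,\ldots,h_m,w)\in\bG^{m+1}:h_iw\in Z\text{ for all }i\}
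\]
is defined over $\bb Q$ and is isomorphic to $Z^m\times\bG$. Its dimension is at
most $m(m-2)+m<m^2$, so its projection to $\bG^m$ is not dense. Let
$R_0\in\bb Q[\bG^m]$ be a non-zero function vanishing on this projection. By the
Nullstellensatz, a power of $R_0$ lies in the ideal of $\bb Q[\bG^{m+1}]$
generated by the functions $P_j(h_iw)$. Clearing denominators, we obtain integer
polynomials $R$ and $B_{ij}$ such that
\[
R(h_1,\ldots,h_m)=\sum_{i,j}B_{ij}(h_1,\ldots,h_m,w)\,P_j(h_iw)
\qquad\text{on }\bG^{m+1}.\qedhere
\]
\end{proof}

The second lemma uses the codimension in an essential way.

\begin{lemma}\label{lem-F}
There is $C_1>0$ such that, for every $M\geq1$, there is an integer polynomial
$F_M(h_1,\ldots,h_M,w)$ with the following properties. It is not identically zero
on $\bG^{M+1}$, and its degree in the entries of $w$ is at most $C_1\sqrt M$. For
all $h_1,\ldots,h_M,w\in\Gamma$ and all $i$, every integer dividing $D(h_iw)$
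divides $F_M(h_1,\ldots,h_M,w)$.
\end{lemma}

\begin{proof}
By \ref{A2}, the group $\bG$ lies in $\SL_d$, so it is closed in the space of
matrices. Let $\mathscr A=\bb Q[\bG]$, let $\mathscr A_\ell$ be the image in
$\mathscr A$ of the polynomials of degree at most $\ell$, and let $\mathfrak a$ be
the ideal of $\mathscr A$ generated by $P_1,\ldots,P_r$. The degree of an affine
Hilbert polynomial is the dimension of the corresponding variety
\cite[Chapter 9]{CLO}. Hence, for all $\ell\geq1$,
\[
\dim\mathscr A_\ell\geq c\,\ell^m,\qquad
\dim\mathscr A_\ell/(\mathscr A_\ell\cap\mathfrak a)\leq C\ell^{m-2}.
\]
Let $\bb K$ be the function field of $\bG^M$ over $\bb Q$, and let
$h_1,\ldots,h_M\in\bG(\bb K)$ be the coordinates of the generic point. The
substitution $w\mapsto h_iw$ is an invertible linear change of variables which
preserves $\bG$. It therefore induces an automorphism $\tau_i$ of the
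$\bb K$-algebra $\mathscr A\otimes\bb K$ which preserves
$\mathscr A_\ell\otimes\bb K$. Each of the $M$ subspaces
\[
\tau_i\big((\mathscr A_\ell\cap\mathfrak a)\otimes\bb K\big)\subset
\mathscr A_\ell\otimes\bb K
\]
has codimension at most $C\ell^{m-2}$. Let $\ell$ be the smallest integer with
$c\,\ell^2>CM$; then $\ell\leq C_1\sqrt M$, with $C_1$ independent of $M$. For
this $\ell$, the subspaces have a common non-zero element $F$. For each $i$ we can
write
\[
F(w)=\sum_jB_{ij}(w)P_j(h_iw),\qquad B_{ij}\in\mathscr A\otimes\bb K .
\]
After multiplication by a suitable non-zero element of $\bb Q[\bG^M]$, the
functions $F$ and $B_{ij}$ are represented by integer polynomials in
$(h_1,\ldots,h_M,w)$, and $F$ still has degree at most $\ell$ in $w$. The $M$
identities then hold at every point of $\bG^{M+1}$. We take $F_M=F$.
\end{proof}

For $M\geq m$ and $\mathbf h=(h_1,\ldots,h_M)$, put
\[
R_M(\mathbf h)=\prod_{i_1<\cdots<i_m}R(h_{i_1},\ldots,h_{i_m}).
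\]
Since $\bG^{M+1}$ is irreducible, $F_MR_M$ does not vanish identically on it.

\begin{proposition}\label{prop-key}
For every $M\geq m$ there is $C_M>0$ such that, for all
$h_1,\ldots,h_M,w\in\Gamma$ with $F_M(\mathbf h,w)R_M(\mathbf h)\neq0$,
\[
\min_{1\leq i\leq M}\log D(h_iw)\leq\frac{mC_1}{\sqrt M}\log\|w\|
+C_M\Big(1+\max_i\log\|h_i\|\Big).
\]
\end{proposition}

\begin{proof}
Write $F=F_M(\mathbf h,w)$. By Lemma \ref{lem-F}, each $D(h_iw)$ is finite and
divides $F$. Fix a prime $p$, and arrange the $p$-adic valuations of the
$D(h_iw)$ as $b_1\geq\cdots\geq b_M$. Then $b_1\leq v_p(F)$. Lemma \ref{lem-R},
applied to the indices of the $m$ largest valuations, gives
$b_m\leq v_p(R_M(\mathbf h))$. Therefore
\[
b_1+\cdots+b_M\leq m\,v_p(F)+M\,v_p(R_M(\mathbf h)).
\]
This holds for every $p$, so that
\[
\prod_{i=1}^MD(h_iw)\leq|F|^m\,|R_M(\mathbf h)|^M .
\]
Take logarithms and divide by $M$. Then bound the two polynomials using their
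degrees, noting that $\|g\|\geq1$ for $g\in\Gamma$.
\end{proof}

\subsection{Large and small divisors}

\begin{proposition}\label{prop-large}
For every $\ee>0$ there are $c,C>0$ such that
$\bb P(D(G_n)>e^{\ee n})\leq Ce^{-cn}$ for all $n\geq1$.
\end{proposition}

\begin{proof}
Choose $M\geq m$ with $mC_1L/\sqrt M\leq\ee/3$. Then choose
$\delta\in(0,\frac12)$ with $C_ML\delta\leq\ee/3$. Let $n$ be large, and put
$k=\lfloor\delta n\rfloor$ and $W=G_{n-k}$. Let $H_1,\ldots,H_M$ be independent
copies of $G_k$, independent of $W$. Each $H_iW$ has the law of $G_n$, and these
matrices are independent given $W$. By Jensen's inequality,
\[
\bb P\big(D(G_n)>e^{\ee n}\big)^M
\leq\bb E\Big[\bb P\big(D(H_1W)>e^{\ee n}\,\big|\,W\big)^M\Big]
=\bb P\Big(\min_iD(H_iW)>e^{\ee n}\Big).
\]
By Lemma \ref{lem-nonvan} and \eqref{eq-norm}, with probability at least
$1-Ce^{-ck}$ we have
\[
F_M(\mathbf H,W)R_M(\mathbf H)\neq0,\qquad\|W\|\leq e^{Ln},\qquad
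\max_i\|H_i\|\leq e^{Lk}.
\]
On this event Proposition \ref{prop-key} gives
$\min_i\log D(H_iW)\leq\frac23\ee n+C_M\leq\ee n$. Hence
$\bb P(D(G_n)>e^{\ee n})\leq(Ce^{-ck})^{1/M}$.
\end{proof}

The small divisors are not necessarily square-free. The next estimate covers them
without using expansion modulo prime powers.

\begin{proposition}\label{prop-small}
There are $\beta\in(0,1)$ and $C_2\geq1$ such that, with
\[
b(q)=C_2^{1+\omega(q)}\,q^{-\beta}\rad(q)^{-3/2},
\]
we have $\bb P(q\mid D(G_nw))\leq b(q)$ for all $q\geq1$, $n\geq A\log q$ and
$w\in\Gamma$. Also $\hh_n(q\mid D)\leq b(q)$ for all $n$ and $q$. Moreover,
\begin{equation}\label{eq-sum}
b(q)\leq Cq^{-\beta},\qquad\sum_{q\geq1}q^{\beta/2}\,b(q)^{3/4}<\infty .
\end{equation}
\end{proposition}

\begin{proof}
Applying \eqref{eq-sqfree} to $\rad(q)$, we get
\begin{equation}\label{eq-first}
\bb P\big(q\mid D(G_nw)\big)\leq C^{1+\omega(q)}\rad(q)^{-2}.
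\end{equation}
For a second bound, let $q$ be large and let $k=\lfloor\alpha\log q\rfloor\leq n$,
where $\alpha\in(0,1)$ satisfies $\alpha L\deg R\leq\frac12$. Let $H_1,\ldots,H_m$
be independent copies of $G_k$. By Lemma \ref{lem-R}, for any $w'\in\Gamma$,
\[
\bb P\big(q\mid D(G_kw')\big)^m\leq\bb P\big(q\mid R(H_1,\ldots,H_m)\big).
\]
If all the $\|H_i\|$ are at most $e^{Lk}$, then
$|R(H_1,\ldots,H_m)|\leq C\sqrt q<q$, so this integer is divisible by $q$ only if
it is zero. By Lemma \ref{lem-nonvan} and \eqref{eq-norm}, the right-hand side is
at most $Ce^{-ck}$. Conditioning on $w'=G_{n-k}w$, we obtain
\begin{equation}\label{eq-second}
\bb P\big(q\mid D(G_nw)\big)\leq Cq^{-c}.
\end{equation}
The geometric mean of \eqref{eq-first} and \eqref{eq-second}, with weights $3/4$
and $1/4$, is the required bound. The bound for $\hh_n$ follows from Lemma
\ref{lem-equi}, by letting $n\to\infty$ along a residue class modulo the period.

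The first assertion of \eqref{eq-sum} holds because $C_2p^{-3/2}>1$ for only
finitely many $p$. The series is bounded by
\[
C\prod_p\Big(1+Cp^{-9/8}\sum_{j\geq1}p^{-j\beta/4}\Big)<\infty .\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{thm-tail} and \ref{thm-law}}

\begin{proof}[Proof of Theorem \ref{thm-tail}]
By Propositions \ref{prop-large} and \ref{prop-small},
\[
\bb P\big(D(G_n)>e^k\big)\leq\sum_{e^k<q\leq e^{n/A}}b(q)
+\bb P\big(D(G_n)>e^{n/A}\big)\leq Ce^{-\beta k/2}+Ce^{-cn}.
\]
This gives \eqref{eq-tail}. In the same way, by \eqref{eq-sqfree}, the
probability in \eqref{eq-sieve} is at most
$\sum_{T<p\leq e^{n/A}}Cp^{-\varrho}+Ce^{-cn}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-law}]
By Proposition \ref{prop-small},
\begin{equation}\label{eq-haartail}
\hh_n(D>K)\leq\sum_{q>K}b(q)\leq CK^{-\beta/2},
\end{equation}
so $D$ is almost surely finite. For an integer $K\geq1$, let $D_K(g)$ be the
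largest divisor of $K!$ which divides $D(g)$. It depends only on $g\bmod K!$, and
it equals $D(g)$ when $D(g)\leq K$. Thus, on $\{D\leq K\}$, the map $\Xi$ agrees
with a function of $g\bmod K!$. The convergence in total variation follows from
Lemma \ref{lem-equi} with $q=K!$, together with \eqref{eq-tail} and
\eqref{eq-haartail}, on letting first $n\to\infty$ and then $K\to\infty$.

To prove \eqref{eq-coprime}, let $K=e^{\ee n}$ with a small $\ee>0$. Write
$\mathrm{Mob}$ for the M\"obius function, and set
\[
I(g)=\sum_{q\leq K}\mathrm{Mob}(q)\one_{\{q\mid D(g)\}} .
\]
Then $I=\one_{\{D=1\}}$ on $\{D\leq K\}$. On $\{D=\infty\}$ we have $|I|\leq K$.
This event contributes $O(e^{-cn})$ to $\bb E\,I(G_n)$ if $\ee$ is small, by
\eqref{eq-tail} with $k=n$. On $\{K<D<\infty\}$, the number $|I(g)|$ is at most
the number of divisors of $D(g)$, and $D(g)\leq C\|g\|^C$. By the divisor bound,
$|I(g)|\leq C_\alpha\|g\|^\alpha$ there, for every $\alpha>0$. By the
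Cauchy--Schwarz inequality and \ref{A1}, for $\alpha\leq\eta/2$ this event
contributes at most
\[
C_\alpha e^{C\alpha n}\,\bb P(D(G_n)>K)^{1/2},
\]
which is exponentially small when $\alpha$ is small enough. Therefore
\[
\bb P(D(G_n)=1)=\sum_{q\leq K}\mathrm{Mob}(q)\,\bb P(q\mid D(G_n))+O(e^{-cn}).
\]
Only square-free $q$ occur in the sum. By Lemma \ref{lem-equi}, replacing the law
of $G_n$ by $\hh_n$ changes it by $O(K^{d^2+1}e^{-cn})$, with $c$ independent of
$\ee$. By \eqref{eq-haartail}, extending the new sum to all $q$ changes it by
$O(K^{-\beta/2})$. The complete sum equals $\hh_n(D=1)$, and \eqref{eq-coprime}
follows by taking $\ee$ small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-lg}]
By Lemma \ref{lem-sa}(a), there is $q_0$ such that $\Delta$ contains
$\prod_{p\nmid q_0}\bG(\bb Z_p)$. Hence
\[
\hh_n(D=1)=\hh_n\big(p\nmid D\text{ for all }p\mid q_0\big)
\prod_{p\nmid q_0}\big(1-\hh_n(p\mid D)\big).
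\]
Since $\hh_n(p\mid D)\leq b(p)$, the infinite product is positive once $q_0$ is
divisible by enough primes. By hypothesis, there are $n_0$ and $g\in S^{n_0}$
such that no prime factor of $q_0$ divides $D(g)$. So $\hh_{n_0}(D=1)>0$. The
first assertion follows from \eqref{eq-coprime} and the periodicity of $(\hh_n)$,
and the second one then follows from Lemma \ref{lem-nonvan}.
\end{proof}

\section{Proof of the local limit theorem with moderate deviations}

From now on we assume \ref{A1}--\ref{A4}.

\subsection{A change of measure and local bounds}
We collect the facts that we need from \cite[Section 3.1]{XGL23}.

\begin{lemma}[\cite{XGL23}]\label{lem-XGL}
There are $\gamma,s_0,c,C>0$ such that the following holds for all $|s|<s_0$,
$x\in\bb P(V)$ and $y\in\bb P(V^*)$.
\begin{enumerate}
\item[(a)] The operator $\mathscr P_s$ has a positive eigenfunction
$r_s\in\mathscr B_\gamma$ with eigenvalue $\kappa(s)$. It depends analytically on
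$s$, and $r_0=1$. There is a probability measure $\bb Q_s^x$ whose density with
respect to $\bb P$, on the first $n$ steps, is
\[
\kappa(s)^{-n}e^{s\sigma(G_n,x)}\,r_s(G_n\cdot x)/r_s(x).
\]
\item[(b)] For $n\geq k\geq1$, we have
$\bb Q_s^x(\log\delta(y,G_n\cdot x)\leq-k)\leq Ce^{-ck}$.
\item[(c)] For $|u|\leq c$ and $n\geq1$, we have
$|\bb E_{\bb Q_s^x}e^{iu\sigma(G_n,x)}|\leq Ce^{-cnu^2}$.
\item[(d)] For real $u\neq0$ and continuous $\varphi$, we have
$\mathscr P_{iu}^n\varphi\to0$ uniformly.
\end{enumerate}
\end{lemma}

Parts (a) and (b) are Lemmas 3.1 and 3.2 of \cite{XGL23}. Part (c) follows from
Lemma 3.3 there, since $\Lambda''(0)>0$. Part (d) is Lemma 3.4 there for H\"older
functions, and extends to continuous functions by density. We shall decrease
$s_0$ when necessary. Note that under $\bb Q_s^x$, given the first $j$ steps, the
later steps have law $\bb Q_s^{G_j\cdot x}$. Put
\[
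T_n=\sigma(G_n,x)-n\Lambda'(s),\qquad Y_n=\log\delta(y,G_n\cdot x).
\]
By (c) and Esseen's inequality for concentration functions
\cite[Chapter III]{Pet75},
\begin{equation}\label{eq-local}
\sup_{u\in\bb R}\bb Q_s^x\big(T_n\in[u,u+1]\big)\leq\frac C{\sqrt n}.
\end{equation}

Given $|t|\leq a_n$, let $s$ be the solution of
$\Lambda'(s)=\lambda_1+\sigma t/\sqrt n$. Then $s\to0$ uniformly, and
$X_n-\sigma t\sqrt n=T_n+Y_n$. By \eqref{def-zeta}, every bounded function $J$ of
the first $n$ steps satisfies
\begin{equation}\label{eq-change}
\bb E[J]=p_n(t)\,\sigma\sqrt{2\pi n}\;r_s(x)\,
\bb E_{\bb Q_s^x}\Big[\frac{J\,e^{-sT_n}}{r_s(G_n\cdot x)}\Big].
\end{equation}
Observe also that $e^{-cn}=o(p_n(t))$ for every $c>0$, uniformly in $|t|\leq a_n$.

We first add a divisibility condition to \eqref{eq-local}.

\begin{lemma}\label{lem-joint}
There are $s_0,c,C>0$ such that, for all $|s|<s_0$, $n\geq4$, $x$, $y$,
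$u\in\bb R$ and all integers $0\leq i\leq n/2$ and $1\leq q\leq e^{n/(4A)}$,
\[
\bb Q_s^x\big(T_n\in[u,u+1],\ Y_n\leq-i,\ q\mid D(G_n)\big)
\leq\frac C{\sqrt n}\,e^{-ci}\,b(q)^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $k'=\lceil A\log q\rceil$ and $k=\max\{1,i,k'\}\leq n/2$. The density of
$\bb Q_s^x$ on $k'$ steps is at most
$C\kappa(s)^{-k'}\prod_{j\leq k'}N(g_j)^{|s|}$. By \ref{A1}, its norm in
$L^{10}(\bb P)$ is at most $Cq^{\beta/40}$ if $s_0$ is small. H\"older's
inequality, Proposition \ref{prop-small} and \eqref{eq-sum} give, uniformly in $x$
and $w\in\Gamma$,
\[
\bb Q_s^x\big(q\mid D(G_{k'}w)\big)\leq Cq^{\beta/40}b(q)^{9/10}\leq Cb(q)^{7/8}.
\]
Similarly, $\bb E_{\bb Q_s^x}N(G_k)^{\eta/2}\leq e^{Ck}$.

Now condition on the first $n-k$ steps. By the Markov property, the two bounds
above and Lemma \ref{lem-XGL}(b), the events
\[
\{q\mid D(G_n)\},\qquad\{Y_n\leq-i\},\qquad\{T_n-T_{n-k}\in[j,j+1)\}
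\]
have conditional probabilities at most $Cb(q)^{7/8}$, $Ce^{-ci}$ and
$Ce^{-c(|j|-Ck)_+}$, respectively. Taking a weighted geometric mean, we see that
their intersection has conditional probability at most
\[
Cb(q)^{4/5}e^{-ci}e^{-c(|j|-Ck)_+},
\]
with a smaller $c$. If the third event occurs and $T_n\in[u,u+1]$, then $T_{n-k}$
lies in $[u-j-1,u-j+1]$, which has probability at most $C/\sqrt n$ by
\eqref{eq-local}. Summing over $j\in\bb Z$ gives the bound
$Cn^{-1/2}k\,b(q)^{4/5}e^{-ci}$. Finally,
$k\leq C(1+i)(1+\log q)\leq C(1+i)b(q)^{-1/20}$.
\end{proof}

\begin{lemma}\label{lem-trunc}
Let $u_0,\ee>0$. For all sufficiently large $K$ and $n$, the following holds
uniformly in $|t|\leq a_n$, $v$ and $f$. If $\tau$ is any function on
$\{1,2,\ldots,\infty\}$ with $0\leq\tau(q)\leq\log q$, then
\[
\bb P\Big(|X_n-\tau(D(G_n))-\sigma t\sqrt n|\leq u_0,\ \text{ and }\
D(G_n)>K\text{ or }Y_n<-K\Big)\leq\ee\,p_n(t).
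\]
\end{lemma}

\begin{proof}
The events $\{D(G_n)>e^{n/(4A)}\}$ and $\{Y_n\leq-n/2\}$ have probability
$O(e^{-cn})=o(p_n(t))$, by Proposition \ref{prop-large} and by Lemma
\ref{lem-XGL}(b) with $s=0$. Split the rest of the event according to
$D(G_n)=q$ and $Y_n\in(-i-1,-i]$. On such a piece, $T_n$ lies in a fixed interval
of length $2u_0+1$, and $|T_n|\leq i+\log q+u_0+1$. By \eqref{eq-change} and Lemma
\ref{lem-joint}, when $|s|$ is small the piece has probability at most
\[
Cp_n(t)\,e^{|s|(i+\log q)}e^{-ci}b(q)^{3/4}
\leq Cp_n(t)\,e^{-ci/2}q^{\beta/2}b(q)^{3/4}.
\]
By \eqref{eq-sum}, the sum of $e^{-ci/2}q^{\beta/2}b(q)^{3/4}$ over the pairs with
$q>K$ or $i>K-1$ tends to $0$ as $K\to\infty$.
\end{proof}

\subsection{The perturbed operator modulo a fixed integer}
Fix $q\geq1$. Let $\mathscr B_{\gamma,q}$ be the space of functions $\Psi$ on
$\bb P(V)\times\Theta_q$ which are $\gamma$-H\"older in the first variable and
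satisfy $\Psi(x,\cdot)\in\mathscr H_q$ for all $x$. Define
\[
\mathscr L_z\Psi(x,a)=\int e^{z\sigma(g,x)}\Psi(g\cdot x,ga)\,\mu(dg).
\]
This is a finite matrix of operators of the same form as $\mathscr P_z$, with
$\mu$ restricted to residue classes. Thus, for small $\gamma$, it is a bounded
operator on $\mathscr B_{\gamma,q}$ which depends analytically on $z$ in a strip
around the imaginary axis; see \cite{BL85,BQ16}.

\begin{proposition}\label{prop-twist}
Let $\gamma>0$ be small enough. For every $u_1>0$ there are $s_1,c,C>0$ such that
$\|\mathscr L_{s+iu}^n\|\leq Ce^{-cn}$ on $\mathscr B_{\gamma,q}$, for all
$|s|\leq s_1$, $|u|\leq u_1$ and $n\geq1$.
\end{proposition}

\begin{proof}
By continuity and compactness, it suffices to show that $\mathscr L_{iu}$ has
spectral radius less than $1$ for each real $u$. Le Page's contraction inequality
\cite{LeP82,BL85} provides, for small $\gamma$, an integer $n_0$ such that
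\begin{equation}\label{eq-lepage}
\bb E\,d(G_{n_0}\cdot x,G_{n_0}\cdot x')^\gamma\leq\tfrac12\,d(x,x')^\gamma,
\qquad x,x'\in\bb P(V).
\end{equation}
We also have $|\sigma(g,x)-\sigma(g,x')|\leq CN(g)^2d(x,x')$. Therefore
\[
\|\mathscr L_{iu}^{n_0}\Psi\|_\gamma\leq\tfrac12\|\Psi\|_\gamma+C_u\|\Psi\|_\infty,
\qquad\|\mathscr L_{iu}\Psi\|_\infty\leq\|\Psi\|_\infty .
\]
By Hennion's theorem \cite{Hen93}, the spectral radius is at most $1$ and the
essential spectral radius is less than $1$. It remains to exclude a relation
$\mathscr L_{iu}\Psi=\alpha\Psi$ with $|\alpha|=1$ and $\Psi\neq0$.

\emph{The case $u=0$.} Write $G_n=HW$ with $W=G_{\lfloor n/2\rfloor}$. By
\eqref{eq-lepage},
\[
\mathscr L_0^n\Psi(x,a)=\bb E\,\Psi(HW\cdot x,HWa)=\bb E\,\Psi(H\cdot x,HWa)+o(1).
\]
Given $H$, the function $w\mapsto\Psi(H\cdot x,Hwa)$ belongs to $\mathscr H_q$. So
the last expectation tends to $0$ by Lemma \ref{lem-equi}, and $\Psi=0$.

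\emph{The case $u\neq0$.} Let $E$ be the set where the function
$x\mapsto\|\Psi(x,\cdot)\|_2$ attains its maximum. For $x\in E$, the vector
$\alpha\Psi(x,\cdot)$ is an average of the vectors
$e^{iu\sigma(g,x)}\Psi(g\cdot x,g\,\cdot)$, whose norms are not larger than its
own. By strict convexity, for all $g\in S$ and $a\in\Theta_q$,
\[
g\cdot x\in E,\qquad e^{iu\sigma(g,x)}\Psi(g\cdot x,ga)=\alpha\Psi(x,a).
\]
Put $\varphi_j(x)=\sum_a\Psi(x,a)^j$ for $j\geq1$. Raising the last identity to
the power $j$, summing over $a$ and iterating, we get
$\mathscr P_{iju}^n\varphi_j(x)=\alpha^{jn}\varphi_j(x)$ for $x\in E$. By Lemma
\ref{lem-XGL}(d), all the power sums $\varphi_j$ vanish on $E$. By Newton's
identities, $\Psi(x,\cdot)=0$ for $x\in E$, so again $\Psi=0$.
\end{proof}

\begin{proposition}\label{prop-cong}
Let $\xi$ be a function on $\Theta_q$, let $\varphi$ be continuous, and let $\psi$
be continuous with compact support. Uniformly in $|t|\leq a_n$, $v$ and $f$,
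\[
\bb E\big[\xi(G_n)\varphi(G_n\cdot x)\psi(X_n-\sigma t\sqrt n)\big]
=p_n(t)\Big[\hh_n(\xi)\,\nu(\varphi)\int_{\bb R}\psi(u)\,du+o(1)\Big].
\]
\end{proposition}

\begin{proof}
If $\xi$ is constant on the cosets of $\Delta_q$, then $\xi(G_n)=\hh_n(\xi)$, and
the assertion is \cite[Theorem 2.2]{XGL23}. We may therefore assume that
$\xi\in\mathscr H_q$, and we must show that the expectation is $o(p_n(t))$.

Let $\rho_K:\bb R\to[0,1]$ be continuous, equal to $1$ on $[-K,0]$ and to $0$ on
$(-\infty,-K-1]$. By Lemma \ref{lem-trunc} with $\tau=0$, inserting the factor
$\rho_K(Y_n)$ changes the expectation by an arbitrarily small multiple of
$p_n(t)$ when $K$ is large. In view of \eqref{eq-change}, it is then enough to
prove that, for fixed $K$,
\begin{equation}\label{eq-goal}
\sqrt n\;\bb E_{\bb Q_s^x}\big[\xi(G_n)\,h_{s,y}(G_n\cdot x,T_n)\big]\to0,
\end{equation}
where
\[
h_{s,y}(x',u)=\frac{\varphi(x')}{r_s(x')}\,e^{-su}\,
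\psi\big(u+\log\delta(y,x')\big)\,\rho_K\big(\log\delta(y,x')\big).
\]
The functions $h_{s,y}$ are uniformly bounded, equicontinuous, and supported in a
common compact set. They thus form a precompact family for the norm
$\sup_{x',u}(1+u^2)|h(x',u)|$. By \eqref{eq-local}, the left-hand side of
\eqref{eq-goal} is bounded by a constant times this norm of $h_{s,y}$. In the same
norm, a continuous function with compact support is a limit of finite sums of
products $\varphi_1(x')\psi_1(u)$, with $\varphi_1$ Lipschitz and $\psi_1$ an
integrable continuous function whose Fourier transform has compact support. To
see this, use a partition of unity in $x'$ and convolve with the Fej\'er kernel in
$u$.

It therefore suffices to prove \eqref{eq-goal} with $h_{s,y}$ replaced by one such
product. Put $\Psi_s(x',a)=r_s(x')\varphi_1(x')\xi(a)$; these functions are
bounded in $\mathscr B_{\gamma,q}$. By Fourier inversion, the expectation equals
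\[
\frac1{2\pi\,\kappa(s)^nr_s(x)}\int_{\bb R}\widehat\psi_1(u)\,e^{-iun\Lambda'(s)}\,
\mathscr L_{s+iu}^n\Psi_s(x,\mathrm{Id})\,du .
\]
Since $s\to0$ and $\kappa(s)\to1$, this is $O(e^{-cn})$ by Proposition
\ref{prop-twist}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-llt}}
Suppose first that $\psi$ is continuous. Fix $\ee>0$ and a large integer $K$, and
recall that $D_K(g)$ is the largest divisor of $K!$ which divides $D(g)$. The
random variable $U_n\psi(X_n^\theta-\sigma t\sqrt n)$ agrees on $\{D(G_n)\leq K\}$
with
\begin{equation}\label{eq-approx}
\sum_{k\leq K}\chi(k)\,\one_{\{D_K(G_n)=k\}}\,\varphi(G_n\cdot x)\,
\psi\big(X_n-\theta\log k-\sigma t\sqrt n\big).
\end{equation}
On $\{D(G_n)>K\}$, each of the two has absolute expectation at most
$C\ee\,p_n(t)$, by Lemma \ref{lem-trunc}. Indeed, $D_K$ is a function of $D$ and
$D_K\leq D$, so both shifts are allowed in that lemma. By Proposition
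\ref{prop-cong} with $q=K!$, the expectation of \eqref{eq-approx} is
\[
p_n(t)\Big[\nu(\varphi)\int_{\bb R}\psi(u)\,du\sum_{k\leq K}\chi(k)\,\hh_n(D_K=k)+o(1)\Big].
\]
By \eqref{eq-haartail}, the last sum differs from $\int\chi(D)\,d\hh_n$ by
$O(K^{-\beta/2})$. Letting $n\to\infty$, then $K\to\infty$ and $\ee\to0$, we
obtain the theorem for continuous $\psi$. If $\psi$ is the indicator of an
interval, we reduce by linearity to $\varphi\geq0$ and $\chi\geq0$, and we bound
$\psi$ from above and from below by continuous functions. \qed

\section{Proof of the Cram\'er type moderate deviation expansions}

\begin{proof}[Proof of Theorem \ref{thm-cramer}]
We prove the expansion for the lower tail, and then indicate the change for the
upper tail. For $0\leq t\leq a_n$, let
\[
\Pi_n(t)=\bb P\big(X_n\leq-\sigma t\sqrt n\big).
\]
By \cite[Theorem 2.1]{XGL23}, it suffices to show that
\begin{equation}\label{eq-ratio}
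\bb E\big[U_n\one_{\{X_n^\theta\leq-\sigma t\sqrt n\}}\big]
=\Pi_n(t)\big[\overline U_n+o(1)\big].
\end{equation}
The same theorem gives $\Pi_n(t)\geq c\,e^{-(1+a_n)^2}$ for large $n$.

Choose $t_n=o(\sqrt n)$ such that $t_n/(1+a_n)\to\infty$. Then
\[
\bb P\big(X_n^\theta\leq-\sigma t_n\sqrt n\big)
\leq\bb P\big(X_n\leq-\tfrac12\sigma t_n\sqrt n\big)
+\bb P\big(\log D(G_n)\geq\tfrac12\sigma t_n\sqrt n\big).
\]
The first term is at most $Ce^{-ct_n^2}$ by \cite[Theorem 2.1]{XGL23}. The second
is at most $Ce^{-ct_n\sqrt n}\leq Ce^{-ct_n^2}$ by Theorem \ref{thm-tail}. Hence
\begin{equation}\label{eq-rem}
\bb P\big(X_n^\theta\leq-\sigma t_n\sqrt n\big)=o(\Pi_n(t)),\qquad\theta\in\{0,1\}.
\end{equation}

Now apply Theorem \ref{thm-llt} to each of the intervals
$(-\sigma t\sqrt n-j-1,\,-\sigma t\sqrt n-j]$, for $0\leq j\leq\sigma t_n\sqrt n$.
They all lie in a range of size $o(n)$, so the error terms are uniform. Summing
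over $j$ and using \eqref{eq-rem}, we obtain
\[
\bb E\big[U_n\one_{\{X_n^\theta\leq-\sigma t\sqrt n\}}\big]
=\big[\overline U_n+o(1)\big]\sum_jp_n\Big(-t-\frac j{\sigma\sqrt n}\Big)+o(\Pi_n(t)).
\]
The case $\varphi=\chi=1$, $\theta=0$ of this identity shows that the sum over $j$
is $(1+o(1))\Pi_n(t)$. This proves \eqref{eq-ratio}.

For the upper tail, we use the intervals
$[\sigma t\sqrt n+j,\,\sigma t\sqrt n+j+1)$ instead. The analogue of
\eqref{eq-rem} follows directly from \cite[Theorem 2.1]{XGL23}, because
$X_n^\theta\leq X_n$. The rest of the argument is unchanged.
\end{proof}

\end{document}
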